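\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[UKenglish]{babel}
\usepackage{enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kk}{\bm{k}}
\newcommand{\ee}{\bm{e}}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Aut}{Aut}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

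\title{Dessins d'enfant, Lorentzian polynomials, and log-concavity in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent
\emph{Abstract.} We prove that the enumeration of dessins d'enfant by number of black vertices is ultra-log-concave, in every genus and for all face degrees. Such inequalities are predicted by the real-rootedness conjecture of Coulter, Do and Moskovsky. As a special case, the number of rooted maps with given genus and number of edges is strictly log-concave in the number of vertices. More generally, we show that the polynomial counting constellations of given genus and face degrees, with one variable for each vertex colour, is Lorentzian.

The proof expresses these counts as top Chern numbers of nef vector bundles on a compactified Hurwitz space. The inequalities then follow from Hodge theory, which applies because that space is irreducible.

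\medskip

\noindent
\emph{2020 Mathematics Subject Classification.} 05A20, 14C17, 14H57, 14N10

\tableofcontents

\section{Introduction} \label{sec:introduction}

In this paper, we prove log-concavity for the enumeration of dessins d'enfant, maps and constellations on a surface of arbitrary genus. Let $D^t_{g,n}(\mu_1, \ldots, \mu_n)$ count connected genus $g$ dessins d'enfant with $n$ labelled faces of degrees $\mu_1, \ldots, \mu_n$. Here the degree of a face is half the length of its boundary, and a dessin $\Gamma$ with $b$ black vertices has weight $t^b / |\Aut \Gamma|$. For $(g,n) = (0,1)$, these are the Narayana polynomials up to scale.

Coulter, Do and Moskovsky proposed that good properties of a sequence of polynomials can survive the passage to higher topology~\cite{CDM}. They conjectured that the polynomials $D^t_{g,n}(\mu_1, \ldots, \mu_n)$ are real-rooted and interlace~\cite[Conjecture~4.11]{CDM}, made parallel conjectures for their deformed monotone Hurwitz numbers, and asked how widespread this behaviour is. Zuo and Luo have recently proved real-rootedness of the deformed monotone Hurwitz numbers in genus zero~\cite{ZL}. For general $(g,n)$, even log-concavity appears to have been unknown for both families. The cut-and-join recursions are of little help, since a sum of log-concave sequences need not be log-concave.

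Our first result establishes log-concavity for dessins d'enfant without any restriction on the topology or the degrees. Throughout, we write
\[
d = \mu_1 + \cdots + \mu_n, \qquad r = d + 2g - 2 + n, \qquad v = d + 2 - 2g - n.
\]
The dessins being counted have $d$ edges and $v$ vertices.

\begin{theoremx}[Log-concavity] \label{thmx:logconcave} ~
\begin{itemize}
\item \emph{Dessins d'enfant} (Corollary~\ref{cor:dessins}) \\
Write $D^t_{g,n}(\mu_1, \ldots, \mu_n) = \sum_{b=1}^{v-1} a_b \, t^b$. Whenever $b + w = v$ and $b, w \geq 2$, we have
\[
a_b^2 \geq \Big( 1 + \frac{1}{d-b} \Big) \Big( 1 + \frac{1}{d-w} \Big) \, a_{b-1} \, a_{b+1} > 0.
\]

\item \emph{Maps and hypermaps} (Corollary~\ref{cor:maps}) \\
The number of rooted maps with given genus and number of edges is a strictly log-concave function of the number of vertices. The same holds for rooted hypermaps with given genus and number of darts.
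\end{itemize}
\end{theoremx}

A dessin d'enfant is encoded by a pair of permutations, and the phenomenon extends to tuples of any size. Define the \emph{length} of a permutation in $S_d$ to be $d$ minus its number of cycles. For $\kk = (k_1, \ldots, k_m)$ with sum $r$, let $C(\kk)$ be $\frac{1}{d!}$ times the number of transitive tuples of permutations with lengths $k_1, \ldots, k_m$ whose product has cycle type $\mu$. These numbers count genus $g$ constellations~\cite{LZ}.

\begin{theoremx}[Lorentzian property, Theorem~\ref{thm:lorentzian}] \label{thmx:lorentzian}
For all $g \geq 0$, all $\mu$ with $d \geq 2$ and all $m \geq 2$, the polynomial
\[
P_{g,\mu}(u_1, \ldots, u_m) = \sum_{k_1 + \cdots + k_m = r} C(\kk) \, u_1^{k_1} \cdots u_m^{k_m}
\]
is Lorentzian in the sense of Br\"and\'en and Huh.
\end{theoremx}

Up to normalisation, $P_{g,\mu}$ is the weighted Hurwitz number with weight function $(1 + u_1 z) \cdots (1 + u_m z)$, which is governed by the topological recursion~\cite{ACEH}. Thus, at the level of log-concavity, the behaviour observed in~\cite{CDM} is shared by the single Hurwitz numbers of every polynomial weight.

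The proof is geometric. Fix points $c_1, \ldots, c_m \in \mathbb{C}$ and consider the Hurwitz space of genus $g$ covers of $\CP$ with profile $\mu$ over infinity, together with a labelling of the fibre over each $c_i$ by $[d] = \{1, \ldots, d\}$. For $A \subseteq [d]$, we evaluate differentials at the points over $c_i$ with labels in $A$. This produces a vector bundle $Q_{i,A}$ of rank $|A|$ on a suitable projective model of the Hurwitz space.

\begin{theoremx}[Chern number formula, Lemma~\ref{lem:nef} and Theorem~\ref{thm:chern}] \label{thmx:chern}
The bundles $Q_{i,A}$ are nef. If the subsets $A_1, \ldots, A_m$ have sizes $k_1, \ldots, k_m$ with sum $r$, then
\[
\int \prod_{i=1}^m c_{k_i}(Q_{i,A_i}) = C(\kk) \prod_{i=1}^m k_i! \, (d-k_i)!.
\]
\end{theoremx}

The bundles in this formula depend on $\kk$, so it does not exhibit $P_{g,\mu}$ as a volume polynomial. We show instead that each relevant Hessian of $P_{g,\mu}$ is an intersection matrix minus a diagonal correction. A theorem of Ross and Toma~\cite{RT1,RT2}, which rests on work of Bloch and Gieseker~\cite{BG}, controls the signature of the intersection matrix. The Hodge index theorem, applied to the total spaces of one-parameter families of covers, shows that the correction is non-negative.

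The strategy of deducing combinatorial log-concavity from the irreducibility of a variety follows Huh~\cite{Huh} and Br\"and\'en and Huh~\cite{BH}. In nearby settings, Ramadas applied the Khovanskii--Teissier inequalities to dynamical degrees of Hurwitz correspondences~\cite{Ram}, and Hashemi obtained Lorentzian polynomials from tautological classes on moduli spaces of curves~\cite{Has}. The use of intersection theory on Hurwitz spaces to count covers is familiar from~\cite{ELSV,LZ}. There is also a literature on log-concavity as the genus varies (see~\cite{CF}, for example), whereas the genus is fixed here.

We do not prove the real-rootedness or interlacing conjectures of~\cite{CDM}. The inequalities of Theorem~\ref{thmx:logconcave} are Newton's inequalities for a binary form of degree $r$, while real-rootedness would give the stronger ones for degree $v-2$. Our results also leave open the log-concavity of deformed monotone Hurwitz numbers, whose weight function has a pole.

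The remaining sections are arranged in the following way.
\begin{itemize}
\item In Section~\ref{sec:constellations}, we define the enumeration, recall Lorentzian polynomials, and determine the support of $P_{g,\mu}$ (Proposition~\ref{prop:support}).
\item In Section~\ref{sec:hurwitz}, we construct the bundles $Q_{i,A}$, locate the zeros of a natural section (Lemma~\ref{lem:zeros}), and derive the Chern number formula (Theorem~\ref{thm:chern}).
\item In Section~\ref{sec:logconcavity}, we find the sign of the diagonal correction (Proposition~\ref{prop:correction}) and deduce Theorems~\ref{thmx:lorentzian} and~\ref{thmx:logconcave}.
\end{itemize}

\section{Constellations} \label{sec:constellations}

\subsection{The constellation enumeration}

Fix $g \geq 0$, a tuple $\mu = (\mu_1, \ldots, \mu_n)$ of positive integers with sum $d \geq 2$, and an integer $m \geq 2$. For $\kk \in \mathbb{Z}_{\geq 0}^m$, write $|\kk| = \sum k_i$ and $\kk! = \prod k_i!$. The standard basis vectors are denoted by $\ee_1, \ldots, \ee_m$.

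\begin{definition}
For $|\kk| = r$, let $C(\kk)$ be $\frac{1}{d!}$ times the number of tuples $(\sigma_1, \ldots, \sigma_m) \in S_d^m$ such that
\begin{itemize}
\item $\sigma_i$ has $d - k_i$ cycles;
\item $\sigma_1 \cdots \sigma_m$ has cycle type $\mu$; and
\item $\sigma_1, \ldots, \sigma_m$ generate a transitive subgroup.
\end{itemize}
Set $P_{g,\mu} = \sum_{|\kk| = r} C(\kk) \, u_1^{k_1} \cdots u_m^{k_m}$.
\end{definition}

Fix distinct points $c_1, \ldots, c_m \in \mathbb{C}$. By the Riemann existence theorem, $C(\kk)$ counts connected degree $d$ covers $f$ of $\CP$ with profile $\mu$ over $\infty$, with $d - k_i$ points over $c_i$, and with no other branching. Each cover has weight $1/|\Aut f|$, and has genus $g$ by the Riemann--Hurwitz formula.

For $m = 2$, the preimage of an arc from $c_1$ to $c_2$ is a dessin d'enfant. Allowing for the labelling of faces, we obtain
\begin{equation} \label{eq:dessins}
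[t^b] \, D^t_{g,n}(\mu_1, \ldots, \mu_n) = |\Aut \mu| \, C(d-b, d-w), \qquad b + w = v,
\end{equation}
where $\Aut \mu \leq S_n$ is the stabiliser of the tuple $\mu$.

\begin{example}
In $S_3$ there are two 3-cycles, and each is a product of two transpositions in three ways. Hence
\[
P_{0,(3)}(u_1, u_2) = \tfrac{1}{3} u_1^2 + u_1 u_2 + \tfrac{1}{3} u_2^2,
\]
in agreement with $3 D^t_{0,1}(3) = t^3 + 3t^2 + t$.
\end{example}

\subsection{Lorentzian polynomials}

A set $J \subseteq \mathbb{Z}_{\geq 0}^m$ is \emph{M-convex} if, whenever $\kk, \kk' \in J$ and $k_i > k_i'$, there is an index $j$ with $k_j < k_j'$ and $\kk - \ee_i + \ee_j \in J$. We take the characterisation in~\cite[Theorem~2.25]{BH} as our definition.

\begin{definition} \label{def:lorentzian}
A homogeneous polynomial $P$ of degree $r$ with non-negative coefficients is \emph{Lorentzian} if
\begin{itemize}
\item its support is M-convex, possibly empty; and
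\item for each $\kk$ with $|\kk| = r-2$, the Hessian of $\partial^{\kk} P$ has at most one positive eigenvalue.
\end{itemize}
\end{definition}

This class is closed under linear substitutions with non-negative coefficients~\cite[Theorem~2.10]{BH}. A binary form $\sum_k p_k \, u_1^k u_2^{r-k}$ with non-negative coefficients is Lorentzian exactly when the sequence $p_k / \binom{r}{k}$ is log-concave with no internal zeros~\cite[Example~2.26]{BH}. The sequence $p_k$ is then called \emph{ultra-log-concave}.

For $P_{g,\mu}$, the condition on the support is elementary.

\begin{proposition} \label{prop:support}
For $|\kk| = r$, we have $C(\kk) > 0$ if and only if $k_i \leq d-1$ for all $i$. In particular, the support of $P_{g,\mu}$ is M-convex.
\end{proposition}

\begin{proof}
The condition is clearly necessary, and the vectors satisfying it form an M-convex set. For sufficiency, we first describe two moves that preserve the product and the transitivity of a tuple.

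Replacing an adjacent pair $(\sigma, \sigma')$ by $(\sigma \sigma' \sigma^{-1}, \sigma)$ swaps two entries of $\kk$. Next, suppose that $k_1 > k_2$. The cycles of $\sigma_1$ cannot refine those of $\sigma_2$, so there are elements $a, a'$ in the same cycle of $\sigma_1$ and in different cycles of $\sigma_2$. Put $\tau = (a~a')$ and replace $(\sigma_1, \sigma_2)$ by $(\sigma_1 \tau, \tau \sigma_2)$. This changes $(k_1, k_2)$ to $(k_1 - 1, k_2 + 1)$. Since $a$ and $a'$ share a cycle of $\tau \sigma_2$, each orbit of the new group is invariant under $\tau$, and hence under the old group.

Write $r = q(d-1) + \ell$ with $0 \leq \ell \leq d-2$, noting that $q \geq 1$. Every vector satisfying the condition is majorised by $(d-1, \ldots, d-1, \ell, 0, \ldots, 0)$, with $q$ entries equal to $d-1$. It can therefore be reached from that vector by the moves above, and it suffices to realise this extreme case. Transitivity will be automatic, since $\sigma_1$ is a $d$-cycle. Fix a permutation $\varphi$ of cycle type $\mu$, and recall that every even permutation is a product of two $d$-cycles~\cite{Ber}.

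\emph{Case 1.} Suppose $q \geq 2$. Choose any $\sigma_3, \ldots, \sigma_m$ of the required lengths. Then $\varphi (\sigma_3 \cdots \sigma_m)^{-1}$ is even, so it is a product $\sigma_1 \sigma_2$ of two $d$-cycles.

\emph{Case 2.} Suppose $q = 1$. We need a $d$-cycle $\sigma$ such that $\sigma^{-1} \varphi$ has length $\ell = n - 1 + 2g$. The length $n-1$ is attained by joining the cycles of $\varphi$. One of the lengths $d-1$ and $d-2$ is attained by factorising $\varphi$, or its product with a transposition, into two $d$-cycles. Any two $d$-cycles are related by successive conjugations by transpositions, and each of these changes the length of $\sigma^{-1} \varphi$ by $0$ or $\pm 2$. So the length $\ell$ is attained as well.
\end{proof}

\section{Intersection theory on Hurwitz spaces} \label{sec:hurwitz}

\subsection{Covers with labelled fibres}

Let $\mathcal{H}$ be the space of connected degree $d$ covers $f \colon \Sigma \to \CP$ with profile $\mu$ over $\infty$ and with $r$ further branch points, all simple and lying in $\mathbb{C} \setminus \{c_1, \ldots, c_m\}$, together with labellings
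\[
f^{-1}(c_i) = \{x_{i,1}, \ldots, x_{i,d}\}, \qquad 1 \leq i \leq m.
\]
Such objects have no non-trivial automorphisms. Recording the branch points makes $\mathcal{H}$ a finite unramified cover of a configuration space, so it is a smooth variety of dimension $r$. The group $S_d^m$ acts on it by relabelling.

\begin{lemma} \label{lem:irreducible}
The variety $\mathcal{H}$ is irreducible.
\end{lemma}

\begin{proof}
By the theorem of Kluitmann and Natanzon, the space of connected covers with one prescribed profile and otherwise simple branching is irreducible~\cite{Klu,Nat}. It remains to connect the different labellings of a single cover.

Fix $i$ and join $c_i$ to the $r$ simple branch points by arcs that are otherwise disjoint and avoid the other points $c_j$. The corresponding transpositions of $f^{-1}(c_i)$ generate a transitive group, so they generate $S_d$. Drag one branch point along its arc, once around $c_i$, and back again. This returns the same cover, applies the corresponding transposition to the labels over $c_i$, and leaves the other labels unchanged. Such loops generate all of $S_d^m$.
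\end{proof}

Let $\overline{\mathcal{M}}_g(\CP, d)$ be the moduli stack of stable maps. We regard $\mathcal{H}$ as lying in the $md$-fold fibre power of its universal curve, and let $X$ be the normalisation of the closure of $\mathcal{H}$. This is an integral proper Deligne--Mumford stack of dimension $r$. It carries a family of nodal curves $\pi \colon \mathcal{C} \to X$, a map $f \colon \mathcal{C} \to \CP$, and sections $x_{i,a}$ with $f \circ x_{i,a} = c_i$. The sections may collide or pass through nodes.

Fantechi and Pandharipande showed that the branch divisor extends to a morphism on the space of stable maps~\cite{FP}. Its support is the set over which the map fails to be \'etale. For a finite map, each node contributes $2$ to the multiplicity of its image. Subtracting the fixed part $(d-n) \cdot \infty$ gives a morphism
\[
\br \colon X \to \mathrm{Sym}^r \, \CP.
\]
It is quasi-finite on the open set where $f$ contracts no component. Indeed, a given branch divisor then leaves finitely many choices for the normalised cover, for the points glued to form nodes, and for the labels.

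\subsection{Nef bundles of differentials}

Let $\omega$ be the relative dualising sheaf of $\pi$ and let $T \cong \OO(2)$ be the tangent bundle of $\CP$. For any stable map of positive degree, Serre duality gives
\begin{equation} \label{eq:vanishing}
H^1(\omega \otimes f^* \OO(j)) = H^0(f^* \OO(-j))^* = 0 \qquad \text{for } j \geq 1.
\end{equation}
Hence $\E = \pi_*(\omega \otimes f^* T)$ is a vector bundle whose formation commutes with base change. The differential $\dd f$ defines a global section $s$ of $\E$.

\begin{lemma} \label{lem:nef}
The bundle $\E$ is nef.
\end{lemma}

\begin{proof}
Consider a family of stable maps over a smooth projective curve. We are free to replace the base by a finite cover. Choose points $c', c'' \in \CP$ over which the general member is \'etale. After a base change, their $2d$ preimages $y_1, \ldots, y_{2d}$ define a lift of the family to the space of $2d$-pointed stable maps. The pointed family differs from the original only by rational components on which $f$ is constant, and these do not change $\E = (R^1 \pi_* f^* \OO(-2))^*$.

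A vector field vanishing at $c'$ and $c''$ gives a homomorphism $\OO(\sum y_j) \to f^* T$, which is an isomorphism on the general fibre. We obtain a generically bijective homomorphism
\[
\pi_* \, \omega \Big( \sum_j y_j \Big) \to \E.
\]
Taking residues shows that the source is an extension of a trivial bundle by the Hodge bundle $\pi_* \omega$. The Hodge bundle is nef~\cite{Kol}, so the source is nef. Every quotient line bundle of $\E$ thus receives a non-zero map from a nef bundle and has non-negative degree.
\end{proof}

For $1 \leq i \leq m$ and $A \subseteq [d]$, consider the evaluation map over $\mathcal{H}$ given by
\begin{equation} \label{eq:evaluation}
\E \to \OO^A, \qquad \phi \mapsto \Big( \frac{\phi}{\dd f}(x_{i,a}) \Big)_{a \in A}.
\end{equation}
It is surjective by~\eqref{eq:vanishing} with $j = 1$, so it defines a rational section of a Grassmann bundle of $\E$. By Chow's lemma~\cite[Theorem~4.12]{DM} and resolution of singularities, there is a smooth irreducible projective variety $Y$ with a generically finite surjection $\rho \colon Y \to X$ on which all of these rational sections become regular.

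\begin{definition}
Let $Q_{i,A}$ be the quotient bundle of $\rho^* \E$ that extends~\eqref{eq:evaluation}, and let $T_{i,A} = c_{|A|}(Q_{i,A})$ be its top Chern class. We use the normalisation $\int = \frac{1}{\deg \rho} \int_Y$.
\end{definition}

By Lemma~\ref{lem:nef}, each $Q_{i,A}$ is nef. The extension is unique, and any two choices of $Y$ are dominated by a third. Integrals of Chern classes of the $Q_{i,A}$ are therefore independent of $Y$. In particular, they are invariant under the relabelling action of $S_d^m$.

\subsection{The zeros of the section}

Fix subsets $A_1, \ldots, A_m \subseteq [d]$ with sizes $k_1, \ldots, k_m$ and complements $B_1, \ldots, B_m$. The section $s$ induces a section of $\bigoplus_i Q_{i,A_i}$. Let $Z \subseteq X$ be the image of its zero locus, which is closed. Although the boundary of $X$ is complicated, the next lemma shows that $Z$ meets only its mildest part.

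\begin{lemma} \label{lem:zeros}
Suppose that $|\kk| = r$ or $|\kk| = r-1$. At any point of $Z$, the stable map $f_0 \colon \Sigma_0 \to \CP$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The map $f_0$ is finite and $\br(f_0) \geq \sum_i k_i c_i$.
\item If $x_{i,a} = x_{i,a'}$ for distinct $a, a' \in B_i$, then this is a smooth point of $\Sigma_0$.
\item Suppose that $\br(f_0) - \sum_i k_i c_i$ is zero or is a point outside $\{c_1, \ldots, c_m, \infty\}$. Then $\Sigma_0$ is smooth, $f_0$ has profile $\mu$ over $\infty$, and $a \mapsto x_{i,a}$ is a bijection from $B_i$ to the set $f_0^{-1}(c_i)$ for each $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a holomorphic arc in $Y$ with parameter $\tau$, centred at a zero above the given point and lying over $\mathcal{H}$ for $\tau \neq 0$. Let $f_\tau$ be the corresponding maps. Choose small disjoint closed discs $U_1, \ldots, U_m, U_\infty$ centred at $c_1, \ldots, c_m, \infty$, over which $f_0$ is \'etale away from the centres. For $\tau \neq 0$, call a point of the source \emph{distinguished} if it is a pole of $f_\tau$ or is $x_{i,a}$ for some $a \in B_i$.

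We claim that, for small $\tau \neq 0$, every component $W$ of the preimage of one of these discs contains a distinguished point. This is clear over $U_\infty$. Over $U_i$, note that $s(0)$ lies in the kernel of $\E \to Q_{i,A_i}$. Extend it to a section $s'$ of this kernel along the arc and put $\phi = s - s'$. Then $\phi$ vanishes at $\tau = 0$, while for $\tau \neq 0$ we have
\[
\frac{\phi}{\dd f_\tau}(x_{i,a}) = 1 \qquad \text{for all } a \in A_i.
\]
Trivialise $T$ over $\mathbb{C}$ by the coordinate vector field. If all the labels in $W$ belonged to $A_i$, then the residue theorem would give
\[
\frac{1}{2 \pi \mathrm{i}} \oint_{\partial W} \frac{\phi}{f_\tau - c_i} = \deg (f_\tau|_W) \geq 1.
\]
However, the family is \'etale over $\partial U_i$ and $\phi$ tends to zero uniformly there. This proves the claim.

Let $\varepsilon(W)$ be the number of distinguished points in $W$ minus the Euler characteristic of $W$. By the claim, $\varepsilon(W) \geq 0$. The Riemann--Hurwitz formula shows that $U_i$ contains $k_i + \sum_W \varepsilon(W)$ of the $r$ finite branch points and that $U_\infty$ contains $\sum_W \varepsilon(W)$ of them. In each case, the sum is over the components above the disc. This proves the inequality in (a), and shows that the total of all the $\varepsilon(W)$ is at most $r - |\kk| \leq 1$. So every $W$ is a disc with one distinguished point, with at most one exception. The exception is either a disc with two distinguished points or an annulus with one. If there is a branch point of $f_0$ outside the chosen discs, then it has multiplicity one, and the preimage under $f_\tau$ of a small disc around it is also a union of discs.

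The curve $\Sigma_0$ is obtained from the nearby curves by pinching disjoint circles in the interiors of these pieces. If a contractible circle were pinched, then an innermost one would produce a contracted sphere with one node. If two core circles of the annulus were pinched, then there would be a contracted sphere with two nodes. Both contradict stability. Hence $f_0$ is finite, and the only possible node comes from the core of the annulus.

Since $f_0$ is finite and is \'etale over the punctured discs, the limit of each $W$ contains exactly one point over the centre. The annulus has only one distinguished point, which gives (b). Under the hypothesis of (c), every $\varepsilon(W)$ vanishes, and the conclusions follow.
\end{proof}

Let $X^\circ \subseteq X$ be the open set on which $f$ is finite and property (b) holds. Under the hypothesis of the lemma, it contains $Z$. We now show that $Q_{i,A_i}$ is already defined on $X^\circ$.

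Over $X^\circ$, the divisor $F_i = f^{-1}(c_i)$ is finite and flat of degree $d$. Put $\mathcal{V}_i = \pi_* \OO_{F_i}$. By adjunction, the residue pairing
\[
(\phi, h) \mapsto \sum_{x \in F_i} \mathop{\mathrm{Res}}_{x} \frac{h \, \phi}{f - c_i}
\]
identifies $\pi_*(\omega \otimes f^* T|_{F_i})$ with $\mathcal{V}_i^*$. By~\eqref{eq:vanishing}, we obtain a surjection $\E \to \mathcal{V}_i^*$. Over $\mathcal{H}$, it sends $\phi$ to the functional $h \mapsto \sum_a h(x_{i,a}) \, \frac{\phi}{\dd f}(x_{i,a})$. So it sends $s$ to the trace of the algebra $\mathcal{V}_i$, over $\mathcal{H}$ and hence everywhere.

The sections $x_{i,a}$ with $a \in B_i$ define a subscheme of $\mathcal{C}$ that is flat of degree $d - k_i$ over $X^\circ$. Near a smooth point of a fibre it is their sum as Cartier divisors, and near a node at most one of them is present. By flatness and the density of $\mathcal{H}$, this subscheme lies in $F_i$. Its ideal is thus a subbundle $\mathcal{W}_i \subseteq \mathcal{V}_i$ of rank $k_i$. Over $\mathcal{H}$, the ideal is spanned by the idempotents of the points labelled by $A_i$, so the surjection $\E \to \mathcal{W}_i^*$ extends~\eqref{eq:evaluation}. Therefore, over $X^\circ$,
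\begin{equation} \label{eq:trace}
Q_{i,A_i} = \rho^* \mathcal{W}_i^*, \qquad \text{and $s$ induces the restriction of the trace to } \mathcal{W}_i.
\end{equation}

\subsection{The Chern number formula}

\begin{theorem}[Chern number formula] \label{thm:chern}
If $|A_i| = k_i$ and $|\kk| = r$, then
\[
\int \prod_{i=1}^m T_{i,A_i} = C(\kk) \prod_{i=1}^m k_i! \, (d-k_i)!.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:zeros}, each point of $Z$ is one of the covers counted by $C(\kk)$, labelled so that every point over $c_i$ carries exactly one label from $B_i$. A point of ramification index $\nu$ carries $\nu$ labels in total. In particular, $Z$ is finite. By~\eqref{eq:trace}, the integral is the number of zeros of the trace section of $\bigoplus \mathcal{W}_i^*$ on the stack $X^\circ$, counted with multiplicity.

Take any labelled cover of this kind. The deformations of the cover that preserve the profile over $\infty$ are obtained by independently replacing the germ $z^\nu$ of $f - c_i$, at each point over each $c_i$, with
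\[
z^\nu + \alpha_2 z^{\nu-2} + \cdots + \alpha_\nu.
\]
A general such deformation has $r$ distinct simple branch points away from the $c_i$. Keeping track of the labels amounts to factorising this polynomial as $(z - z_1) \cdots (z - z_\nu)$. So the labelled cover lies in $X$, and $X$ has a smooth chart there given by the product of the germs of the spaces $\{z_1 + \cdots + z_\nu = 0\}$.

Suppose that $z_1$ carries the label from $B_i$. The corresponding summand of $\mathcal{W}_i$ has basis $(z - z_1)^j$ for $1 \leq j \leq \nu-1$, and the trace takes the values
\[
\sum_{a=2}^{\nu} (z_a - z_1)^j, \qquad 1 \leq j \leq \nu-1.
\]
These are the first $\nu-1$ power sums in the $\nu-1$ coordinates $z_a - z_1$. Their only common zero is the origin, with multiplicity $(\nu-1)!$.

The fibre over $c_i$ has $(d-k_i)! \, k_i! / \prod (\nu-1)!$ labellings of the required kind, where the product is over its points. Multiplying by the multiplicities cancels the denominator. Each cover $f$ therefore contributes $\prod_i k_i! \, (d-k_i)! / |\Aut f|$, as required.
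\end{proof}

\section{Log-concavity phenomena} \label{sec:logconcavity}

\subsection{The diagonal correction}

Fix an index $i$ and omit it from the notation for now. The standard basis of $\OO^A$ in~\eqref{eq:evaluation} gives a rational section of $\det Q_A$, up to sign. Let $\lambda_A$ be its divisor on $Y$, which represents $c_1(Q_A)$. Define the divisors
\[
\xi_A = \sum_{a \notin A} \big( \lambda_{A \cup \{a\}} - \lambda_A \big), \qquad \Theta_A = \sum_{a \in A} \big( \xi_{A \setminus \{a\}} - \xi_A \big).
\]

For $a \notin A$, the quotient map to $Q_A$ factors through $Q_{A \cup \{a\}}$, since it does so on a dense open set. The kernel of $Q_{A \cup \{a\}} \to Q_A$ is a line bundle of class $\lambda_{A \cup \{a\}} - \lambda_A$. The Whitney formula gives
\begin{equation} \label{eq:raising}
T_A \, \xi_A = \sum_{a \notin A} T_{A \cup \{a\}}.
\end{equation}
Thus, multiplication by $\xi_A$ raises $k_i$ by one. Raising it a second time requires a different divisor, and $\Theta$ measures the discrepancy.

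\begin{proposition} \label{prop:correction}
If $|A_1| + \cdots + |A_m| = r - 1$, then for each $i$ we have
\[
\int \Theta_{i,A_i} \prod_{j=1}^m T_{j,A_j} \geq 0.
\]
\end{proposition}

\begin{proof}
Let $Z \subseteq X^\circ$ be the loci associated with $A_1, \ldots, A_m$. Write $\Theta = \Theta_{i,A_i}$, $B = B_i$ and $x_a = x_{i,a}$.

\emph{Step 1. The divisor away from nodes.} Let $X^{\mathrm{sm}} \subseteq X^\circ$ be the open set where no node lies over $c_i$. On its complement, the branch divisor has multiplicity at least two at $c_i$. Since $\br$ is quasi-finite on $X^\circ$, this complement has codimension at least two.

On $X^{\mathrm{sm}}$, let $\Delta_{aa'}$ be the Cartier divisor where $x_a = x_{a'}$. Near a point of $F_i$, choose a coordinate $z$ along the fibres of $\pi$. Then $f - c_i$ is a unit times $\prod_a (z - z_a)$, where $z_a = z(x_a)$ and the product is over the labels at that point. Regarding $x_a^* \dd f$ as a section of $x_a^* \omega$, we find that
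\begin{equation} \label{eq:df}
\mathrm{div}(x_a^* \dd f) = \sum_{a' \neq a} \Delta_{aa'}.
\end{equation}

For any $A \subseteq [d]$, restriction of differentials to the divisor $\sum_{a \in A} x_a$ is surjective by~\eqref{eq:vanishing}. So it gives the quotient $Q_A$ over $X^{\mathrm{sm}}$. At a point carrying $\ell$ labels from $A$, the corresponding summand has basis $z^j \, \dd z$ for $0 \leq j < \ell$. In this basis,~\eqref{eq:evaluation} has matrix $\big( z_a^j / f'(z_a) \big)$, whose determinant is a Vandermonde determinant divided by $\prod f'(z_a)$. Suppressing pullback by $\rho$, it follows that
\[
\lambda_A = \sum_{a \in A} \sum_{a' \neq a} \Delta_{aa'} - \sum_{\{a,a'\} \subseteq A} \Delta_{aa'} = \sum_{\{a,a'\} \cap A \neq \emptyset} \Delta_{aa'}
\]
over $X^{\mathrm{sm}}$, where $\{a, a'\}$ runs over two-element subsets. Consequently, over $X^{\mathrm{sm}}$,
\begin{equation} \label{eq:theta}
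\xi_A = 2 \sum_{\{a,a'\} \cap A = \emptyset} \Delta_{aa'} \qquad \text{and} \qquad \Theta = 2 \sum_{a \in B} \sum_{a' \notin B} \Delta_{aa'}.
\end{equation}

\emph{Step 2. Reduction to curves.} For distinct $a, a' \in B$, the divisor $\Delta_{aa'}$ is Cartier on all of $X^\circ$, since these sections meet only at smooth points. So we may define a Cartier divisor on $X^\circ$ by
\[
\Theta' = \sum_{a \in B} \mathrm{div}(x_a^* \dd f) - 2 \sum_{\{a,a'\} \subseteq B} \Delta_{aa'}.
\]
By~\eqref{eq:df} and~\eqref{eq:theta}, we have $\Theta = 2 \rho^* \Theta'$ over $X^{\mathrm{sm}}$. The complement of $X^{\mathrm{sm}}$ has codimension at least two, so
\begin{equation} \label{eq:pushforward}
\rho_* [\Theta] = 2 \deg(\rho) \, [\Theta'] \qquad \text{as cycles on } X^\circ.
\end{equation}

Let $0^!$ be the refined Gysin map defined by the trace section of $\bigoplus_j \mathcal{W}_j^*$. It takes cycles on $X^\circ$ to classes on the proper zero locus $Z$, and it commutes with proper pushforward and with intersection by Cartier divisors. See~\cite[Chapter~6 and Section~14.1]{Ful}, and~\cite{Vis} for stacks. All zeros of our section on $Y$ lie over $X^\circ$, so~\eqref{eq:trace} and~\eqref{eq:pushforward} give
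\[
\int \Theta \prod_{j=1}^m T_{j,A_j} = 2 \deg \big( c_1(\OO(\Theta')) \cap 0^! [X^\circ] \big).
\]

By Lemma~\ref{lem:zeros}(a), the morphism $\br$ maps $Z$ quasi-finitely into the line of divisors of the form $\sum_j k_j c_j + u$ with $u \in \CP$. As $Z$ is locally cut out by $r-1$ equations, each of its components is a curve dominating this line. Since this is the expected dimension, $0^! [X^\circ]$ is a non-negative combination of these components. It now suffices to show that $\OO(\Theta')$ has non-negative degree on any smooth projective curve $\Gamma$ that covers a component of $Z$.

\emph{Step 3. The Hodge index theorem.} By Lemma~\ref{lem:zeros}(c), the general curve in the family over $\Gamma$ is smooth, and the sections $x_a$ with $a \in B$ are distinct. Let $\mathcal{S} \to \Gamma$ be the minimal resolution of the total space, and use the same notation for the lifted sections. The singularities being resolved are of type $A$, so $\omega$ pulls back to $\omega_{\mathcal{S}/\Gamma}$. By adjunction, $\deg x_a^* \omega = - x_a \cdot x_a$. Moreover, $\deg \Delta_{aa'} = x_a \cdot x_{a'}$ for distinct $a, a' \in B$, because these sections meet only where the resolution is an isomorphism. Therefore,
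\[
\deg_\Gamma \OO(\Theta') = - \Big( \sum_{a \in B} x_a \Big)^2.
\]

Let $F$ be the class of a fibre of $f \colon \mathcal{S} \to \CP$. It is numerically non-zero and satisfies $F^2 = 0$. We also have $F \cdot x_a = 0$, since $f$ is constant on $x_a$. By the Hodge index theorem, every class orthogonal to $F$ has non-positive square. So the degree above is non-negative.
\end{proof}

\subsection{The Lorentzian property}

The last ingredient is the following form of the Hodge--Riemann relations.

\begin{theorem}[Ross and Toma~{\cite[Proposition~3.1]{RT1}, \cite[Theorem~7.2]{RT2}}] \label{thm:rosstoma}
Let $Y$ be a smooth irreducible complex projective variety of dimension $r \geq 2$, and let $Q$ be a nef vector bundle of rank $r-2$ on $Y$. Then the form $(\alpha, \beta) \mapsto \int_Y c_{r-2}(Q) \, \alpha \beta$ on $H^{1,1}(Y; \mathbb{R})$ has at most one positive eigenvalue.
\end{theorem}

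\begin{theorem}[Lorentzian property] \label{thm:lorentzian}
The polynomial $P_{g,\mu}(u_1, \ldots, u_m)$ is Lorentzian.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:support}, only the Hessian condition of Definition~\ref{def:lorentzian} remains. Let $|\kk| = r - 2$. We may assume that $k_i \leq d-1$ for all $i$, as otherwise $\partial^{\kk} P_{g,\mu} = 0$. The Hessian of $\partial^{\kk} P_{g,\mu}$ has entries
\[
H_{ij} = (\kk + \ee_i + \ee_j)! \, C(\kk + \ee_i + \ee_j).
\]

Choose subsets $A_i$ of size $k_i$ and set
\[
G_{ij} = \int \xi_{i,A_i} \, \xi_{j,A_j} \prod_{l=1}^m T_{l,A_l}, \qquad \kappa = \prod_{l=1}^m (d - k_l)!.
\]
The product $\prod T_{l,A_l}$ is the top Chern class of the nef bundle $\bigoplus Q_{l,A_l}$, which has rank $r-2$. So the matrix $G$ has at most one positive eigenvalue, by Theorem~\ref{thm:rosstoma}.

For $i \neq j$, equation~\eqref{eq:raising} expresses $G_{ij}$ as a sum of $(d-k_i)(d-k_j)$ integrals of the type in Theorem~\ref{thm:chern}. Each has size vector $\kk + \ee_i + \ee_j$, and we obtain $G_{ij} = \kappa H_{ij}$.

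For $i = j$, write $A = A_i$ and again omit the index $i$. Applying~\eqref{eq:raising} twice gives
\[
T_A \, \xi_A^2 = \sum_{\substack{a, a' \notin A \\ a \neq a'}} T_{A \cup \{a, a'\}} + \sum_{a \notin A} T_{A \cup \{a\}} \big( \xi_A - \xi_{A \cup \{a\}} \big).
\]
Multiply by $\prod_{l \neq i} T_{l,A_l}$ and integrate. The first sum has $(d-k_i)(d-k_i-1)$ terms and contributes $\kappa H_{ii}$, by Theorem~\ref{thm:chern}. This includes the case $k_i = d-1$, in which both quantities vanish.

In a term of the second sum, put $A' = A \cup \{a\}$. Invariance under permutations of the labels in $A'$ shows that
\[
\int T_{A'} \big( \xi_{A' \setminus \{a\}} - \xi_{A'} \big) \prod_{l \neq i} T_{l,A_l} = \frac{1}{k_i + 1} \int \Theta_{A'} \, T_{A'} \prod_{l \neq i} T_{l,A_l},
\]
which is non-negative by Proposition~\ref{prop:correction}.

We conclude that $\kappa H = G - \mathrm{diag}(\delta_1, \ldots, \delta_m)$ with every $\delta_i \geq 0$. Subtracting a positive semidefinite matrix cannot increase the number of positive eigenvalues, so $H$ has at most one.
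\end{proof}

\begin{remark}
The argument explains why the natural setting is the connected enumeration with fixed genus and face degrees. By Lemma~\ref{lem:irreducible}, these data single out one irreducible Hurwitz space, and irreducibility is what limits the form in Theorem~\ref{thm:rosstoma} to a single positive direction.
\end{remark}

\subsection{Dessins d'enfant, maps and hypermaps}

\begin{corollary} \label{cor:dessins}
Write $D^t_{g,n}(\mu_1, \ldots, \mu_n) = \sum_{b=1}^{v-1} a_b \, t^b$. If $b + w = v$ and $b, w \geq 2$, then
\[
a_b^2 \geq \Big( 1 + \frac{1}{d-b} \Big) \Big( 1 + \frac{1}{d-w} \Big) \, a_{b-1} \, a_{b+1} > 0.
\]
\end{corollary}

\begin{proof}
Put $k = d-b$ and $l = d-w$, so that $k + l = r$ and $1 \leq k, l \leq d-2$. Theorem~\ref{thm:lorentzian} with $m = 2$ gives
\[
\big( k! \, l! \, C(k,l) \big)^2 \geq (k+1)! \, (l-1)! \, C(k+1,l-1) \cdot (k-1)! \, (l+1)! \, C(k-1,l+1).
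\]
The right side is positive by Proposition~\ref{prop:support}. Now apply~\eqref{eq:dessins}.
\end{proof}

Finally, we specialise to rooted hypermaps and to rooted maps, whose enumeration by genus goes back to Walsh and Lehman~\cite{WL}.

\begin{corollary} \label{cor:maps}
Fix $g \geq 0$. Each of the following sequences in $b$ has no internal zeros and is strictly log-concave on its support.
\begin{enumerate}[label=(\alph*)]
\item The number of rooted genus $g$ maps with $e$ edges and $b$ vertices, for fixed $e \geq 1$.
\item The number of rooted genus $g$ hypermaps with $d$ darts and $b$ vertices, for fixed $d \geq 2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), colour the vertices of a map black, place a white vertex in each face, join it to each corner of that face, and erase the original edges. This is the classical bijection onto genus $g$ dessins d'enfant with $e$ faces, each of degree $2$. So the number of rooted maps is $\frac{2e}{e!} \, [t^b] \, D^t_{g,e}(2, \ldots, 2)$, and Corollary~\ref{cor:dessins} applies.

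For (b), a hypermap is a transitive triple of permutations whose product is the identity, and its vertices are the cycles of the first permutation. Take $m = 3$ and $\mu = (1, \ldots, 1)$. The number of rooted hypermaps with $b$ vertices is the coefficient of $u_1^{d-b} u_2^{r-d+b}$ in $d \, P_{g,\mu}(u_1, u_2, u_2)$. This binary form is obtained from a Lorentzian polynomial by a non-negative linear substitution, so its coefficients are ultra-log-concave with no internal zeros.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACEH} A. Alexandrov, G. Chapuy, B. Eynard and J. Harnad. Weighted Hurwitz numbers and topological recursion. \emph{Comm. Math. Phys.} 375, 2020.

\bibitem{Ber} E. Bertram. Even permutations as a product of two conjugate cycles. \emph{J. Combin. Theory Ser. A} 12, 1972.

\bibitem{BG} S. Bloch and D. Gieseker. The positivity of the Chern classes of an ample vector bundle. \emph{Invent. Math.} 12, 1971.

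\bibitem{BH} P. Br\"and\'en and J. Huh. Lorentzian polynomials. \emph{Ann. of Math.} 192, 2020.

\bibitem{CF} Y. Chen and W. Fang. A character approach to directed genus distribution of graphs: the bipartite single-black-vertex case. arXiv:2005.11703.

\bibitem{CDM} X. Coulter, N. Do and E. Moskovsky. Integration on complex Grassmannians, deformed monotone Hurwitz numbers, and interlacing phenomena. \emph{Canad. J. Math.}, 2025. Numbering follows arXiv:2308.04015.

\bibitem{DM} P. Deligne and D. Mumford. The irreducibility of the space of curves of given genus. \emph{Publ. Math. IH\'ES} 36, 1969.

\bibitem{ELSV} T. Ekedahl, S. Lando, M. Shapiro and A. Vainshtein. Hurwitz numbers and intersections on moduli spaces of curves. \emph{Invent. Math.} 146, 2001.

\bibitem{FP} B. Fantechi and R. Pandharipande. Stable maps and branch divisors. \emph{Compositio Math.} 130, 2002.

\bibitem{Ful} W. Fulton. \emph{Intersection theory}. Second edition, Springer, 1998.

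\bibitem{Has} Hashemi. Lorentzian polynomials from tautological intersections on moduli spaces of curves. arXiv:2612.26722.

\bibitem{Huh} J. Huh. Milnor numbers of projective hypersurfaces and the chromatic polynomial of graphs. \emph{J. Amer. Math. Soc.} 25, 2012.

\bibitem{Klu} P. Kluitmann. Hurwitz action and finite quotients of braid groups. In \emph{Braids}, Contemp. Math. 78, Amer. Math. Soc., 1988.

\bibitem{Kol} J. Koll\'ar. Projectivity of complete moduli. \emph{J. Differential Geom.} 32, 1990.

\bibitem{LZ} S. K. Lando and A. K. Zvonkin. \emph{Graphs on surfaces and their applications}. Springer, 2004.

\bibitem{Nat} S. M. Natanzon. Topology of 2-dimensional coverings and meromorphic functions on real and complex algebraic curves. \emph{Selecta Math. Soviet.} 12, 1993.

\bibitem{Ram} R. Ramadas. Dynamical degrees of Hurwitz correspondences. arXiv:1602.02846.

\bibitem{RT1} J. Ross and M. Toma. Hodge--Riemann bilinear relations for Schur classes of ample vector bundles. arXiv:1905.13636.

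\bibitem{RT2} J. Ross and M. Toma. On Hodge--Riemann cohomology classes. arXiv:2106.11285.

\bibitem{Vis} A. Vistoli. Intersection theory on algebraic stacks and on their moduli spaces. \emph{Invent. Math.} 97, 1989.

\bibitem{WL} T. R. S. Walsh and A. B. Lehman. Counting rooted maps by genus. I. \emph{J. Combin. Theory Ser. B} 13, 1972.

\bibitem{ZL} B. Zuo and X. Luo. Simple real zeros of genus-zero deformed monotone Hurwitz polynomials. arXiv:2612.31266.

\end{thebibliography}

\end{document}
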